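# Quasi-polynomial mortality in finite matrix monoids

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that a set of $n\times n$ matrices over a field of characteristic zero generates a finite monoid. We prove that some product of at most $2^{O(\log^3 n)}$ generators has the minimum rank occurring in the monoid. In particular, if some product is zero, then a product of this length is zero. The best previous bound was $3^{n^2}$, over the rationals.

We also give a polynomial-time algorithm that decides whether a set of rational matrices generates a finite monoid modulo the radical. It follows that finiteness of irreducible matrix monoids is decidable in polynomial time. So is the question whether products of integer matrices, with entries of either sign, grow polynomially or exponentially.

## 1. Introduction

Let $\Sigma$ be a set of $n\times n$ matrices generating a finite monoid $S$. How long a product of generators is needed to reach a given element of $S$?

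For arbitrary elements the answer is exponential. Over $\mathbb Q$, length $2^{O(n^2\log n)}$ suffices [4]. Guttenberg, Lhote, Shirmohammadi and Worrell [7] extend such bounds to quotients of matrix semigroups. They also exhibit a finite monoid, with only trivial subgroups, in which one element requires length $2^{n/2}-1$.

This paper concerns the zero matrix and, more generally, the matrices of minimum rank. If $0\in S$, the length of a shortest zero product is called the *mortality threshold*. Bounding it is the linear form of Černý's problem on reset words, because a word resets a deterministic automaton exactly when it annihilates all differences of states.

### Previous results

- Rystsov conjectured a quadratic upper bound [15] and proved a quadratic lower bound [16].
- Almeida and Steinberg [2] proved the upper bound $(2n-1)^{n^2}$ over $\mathbb Q$.
- Kiefer and Ryzhikov [11] improved this to $3^{n^2}$ in 2026. They list Rystsov's conjecture over $\mathbb Q$ as open.
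- For *nonnegative* integer matrices, Kiefer and Mascle [10] proved the bound $O(n^5)$. Chandelkar and Chadha [5] obtained $O(n^2)$ for a subclass of these.

Both general upper bounds rest on counting the elements of a finite irreducible monoid. Such a monoid can have $3^{\lfloor n^2/4\rfloor}$ elements [11], so counting cannot improve the order of the exponent.

### New results

**Theorem A.** There is an absolute constant $C$ with the following property. Let $F$ be a field of characteristic zero, let $n\ge2$, and suppose that $\Sigma\subseteq M_n(F)$ generates a finite monoid $S$. Then some product of at most
$$2^{C(\log n)^3}$$
elements of $\Sigma$ has the minimum rank occurring in $S$. In particular, if $0\in S$, this bounds the mortality threshold.

The bound does not depend on the field, the number of generators, or the size of $S$.

Characteristic zero is necessary; see also [12]. Over $\mathbb F_p$, the shortest zero product of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\1&1\end{smallmatrix}\right)$ has length $p+1$.

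Our second result concerns deciding finiteness. For rational matrices, the best known upper bound is PSPACE [1]. Polynomial time was known for groups [3] and for irreducible integer semigroups without zero [14]. It was also known for nonnegative integer matrices; see Jungers, Protasov and Blondel [9], who also decide polynomial versus exponential growth in that case and ask about extensions beyond it.

**Theorem B.** Given a finite set $\Sigma\subseteq M_n(\mathbb Q)$, one can decide in deterministic polynomial time whether every eigenvalue of every product over $\Sigma$ is zero or a root of unity. Consequently the following are decidable in polynomial time:

1. whether an irreducible, or completely reducible, set of rational matrices generates a finite monoid;
2. whether an arbitrary finite set of integer matrices has joint spectral radius at most $1$, equivalently whether its products grow at most polynomially.

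We do not obtain a polynomial bound in Theorem A, and we have not optimised the constants. The complexity of finiteness for general reducible monoids also remains open.

### Method

Lemma 2 lowers the rank of a product by one, at the cost of doubling its length. The main work is to speed this up. Proposition 4 multiplies the *corank* by a constant, at polynomial cost. Its proof has three ingredients.

- Short products move kernels into nearly independent positions. We prove this with a submodularity argument in the style of the Harder–Narasimhan filtration [8].
- Integrality makes this independence quantitative in most directions. This is the determinant argument behind Lück's approximation theorem [13].
- A martingale argument gives a Hermitian form that is almost preserved on the image of a random product.

Together these force a random product to have a large generalised kernel.

## 2. Conventions and a first descent

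Matrices act on row vectors from the right, unless we say otherwise. Monoids contain the identity, which is the empty product. We use the same letter for a word and for its product, and write $|w|$ for the length of a word.

The entries of a finite monoid lie in a finitely generated field. In characteristic zero this field embeds in $\mathbb C$, so for Theorem A we assume $F=\mathbb C$.

For an $n\times n$ matrix $s$, the *corank* is $n-\operatorname{rank}s$. The *stable rank* and *stable corank* are
$$\operatorname{sr}(s)=\operatorname{rank}(s^n),\qquad \operatorname{sc}(s)=n-\operatorname{sr}(s).$$
If $s$ lies in a finite monoid, it has an idempotent power $s^\omega$. This idempotent has the same image and kernel as $s^n$. We write $s^{\omega-1}$ for a power of $s$ with $s^{\omega-1}s=s^\omega$.

**Lemma 1.** Let $\phi:\Sigma^*\to M_N(\mathbb C)$ be a homomorphism and let $y\in\mathbb C^N$. The vectors $y\phi(u)$ with $|u|<N$ span the same space as all the vectors $y\phi(u)$.

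*Proof.* The spans for $|u|\le t$ increase with $t$. Once two consecutive spans agree, all later ones agree. ∎

The next lemma uses an invariant ellipsoid, as in [14], and a dimension argument, as in [10].

**Lemma 2.** Suppose that $\Sigma\subseteq M_n(\mathbb C)$ generates a finite monoid $S$ containing $0$. For each nonzero $a\in S$, there is a word $u$ with $|u|\le n^2$ and $\operatorname{rank}(aua)<\operatorname{rank}a$.

*Proof.* Suppose not, and put $E=\operatorname{im}a$. For $|u|\le n^2$, the matrix $ua$ then restricts to an invertible map of $E$. These restrictions generate a finite group, which preserves a positive definite Hermitian form $h$ on $E$.

Choose $y\in E$ with $h(y)=1$. Then $h(yua)-1=0$ whenever $|u|\le n^2$. The left side is a linear function of
$$(1,\;yu\otimes\overline{yu})\in\mathbb C^{n^2+1}.$$
By Lemma 1 it vanishes for every word $u$. This is false when the product of $u$ is zero. ∎

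Iterating Lemma 2 from the identity already bounds the mortality threshold by $(2^n-1)n^2$.

## 3. Short products spread subspaces

The following lemma does not require finiteness.

**Lemma 3.** Let $B$ be a basis of $M_r(\mathbb C)$. Suppose that every product of at most $3r^4$ elements of $B$ has corank at most $d$, where $d<r/2$. For any subspaces $Y,H\subseteq\mathbb C^r$, there is a product $u$ of at most $3r^4$ elements of $B$ such that
$$\dim\{y\in Y:yu\in H\}\le d+\frac{3\dim Y\,\dim H}{r}.$$
The same holds for the action on column vectors.

*Proof.* The column version follows by transposition. Put $k=\dim Y$, which we may assume is positive, and put $T=3r^4$.

Let $u$ be a random word whose length is uniform in $\{0,\dots,T-1\}$ and whose letters are independent and uniform in $B$. For a matrix $v$ and a subspace $U$, define
$$G_v(U)=\mathbb E\dim\{y\in Y:yuv\in U\},\qquad F_v(U)=G_v(U)-\frac{2k}{r}\dim U.$$
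For fixed $v$, these functions take finitely many values. Put $\Psi(v)=\max_UF_v(U)$, so that $0\le\Psi(v)\le k$.

Let $U_0$ maximise $G_I(U)-\frac{3k}{r}\dim U$. It suffices to prove that $U_0=0$. Indeed, we then have
$$G_I(H)-\frac{3k}{r}\dim H\le G_I(0)\le d,$$
so some value of $u$ satisfies the lemma.

**Claim.** If $F_v(U)>\Psi(v)-1/r$, then $U_0v\subseteq U$.

To prove the claim, put $U_1=\{x\in U_0:xv\in U\}$ and
$$p=\dim U_0-\dim U_1=\dim(U+U_0v)-\dim U.$$
For each $u$, consider the subspaces $\{y\in Y:yu\in U_0\}$ and $\{y\in Y:yuv\in U\}$. Their intersection is $\{y\in Y:yu\in U_1\}$. Their sum lies in $\{y\in Y:yuv\in U+U_0v\}$. Taking dimensions and expectations gives
$$G_v(U+U_0v)-G_v(U)\ \ge\ G_I(U_0)-G_I(U_1)\ \ge\ \frac{3kp}{r},$$
where the last step uses the choice of $U_0$. Hence $F_v(U+U_0v)\ge F_v(U)+kp/r$. This forces $p=0$ and proves the claim.

Now start with $v=I$. As long as some $x\in B$ satisfies $\Psi(xv)\ge\Psi(v)+1/(3r^3)$, replace $v$ by $xv$. This stops after at most $3r^3k\le T$ steps. For the final $v$, choose $U$ with $F_v(U)=\Psi(v)$.

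Appending a random letter to $u$ makes its length uniform in $\{1,\dots,T\}$. Therefore the average of $F_{xv}(U)$ over $x\in B$ differs from $F_v(U)$ by at most $k/T\le1/(3r^3)$. It follows that
$$\frac1{r^2}\sum_{x\in B}\bigl(\Psi(xv)-F_{xv}(U)\bigr)\le\frac2{3r^3}.$$
Every summand is nonnegative, so every summand is less than $1/r$. By the claim, $U_0xv\subseteq U$ for all $x\in B$.

Suppose $U_0\ne0$. Since $B$ spans $M_r(\mathbb C)$, we get $\operatorname{im}v\subseteq U$. Thus $\dim U\ge r-d>r/2$, and so $F_v(U)<0$. This contradicts $\Psi(v)\ge0$. ∎

## 4. Amplifying the corank

**Proposition 4.** Let $S\subseteq M_r(\mathbb C)$ be a finite monoid containing a basis $B$ of $M_r(\mathbb C)$. Suppose that every product of at most $3r^4$ elements of $B$ has corank at most $d$. Let $b\in S$ have corank $\delta\ge1$, where
$$100d\le\delta\le r/900.$$
Then some product of at most $r^{6000}$ elements of $B\cup\{b\}$ has stable corank greater than $1.01\,\delta$.

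*Proof.* Note that $r\ge900$. Fix
$$\eta=1/100,\qquad \theta=r^{-700},\qquad T=r^{32}\theta^{-8}=r^{5632}.$$
Call a product of at most $r^{6000}$ elements of $B\cup\{b\}$ *short*. Assume, for a contradiction, that
$$\operatorname{sc}(w)\le(1+\eta)\delta\quad\text{for every short product }w.\tag{1}$$

### Step 1. Five products with nearly independent kernels

Let $H$ be the column kernel of $b$. We construct $c_i=bu_i$ for $i=1,2,3$. The column kernel of $c_i$ is $H_i=\{h:u_ih\in H\}$, and its dimension lies between $\delta$ and $\delta+d$.

Take $u_1=I$. For $i=2,3$, choose $u_i$ by the column version of Lemma 3, with $Y=H_1+\dots+H_{i-1}$. Since $\dim Y\le3\delta$, we obtain
$$\dim(Y\cap H_i)\le d+9\delta^2/r\le2\eta\delta.$$
Hence $\dim(H_1+H_2+H_3)\ge(3-4\eta)\delta$.

In the same way, the row version gives $c_4=b$ and $c_5=u_5b$ whose row kernels span a space of dimension at least $(2-2\eta)\delta$.

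For $1\le i\le5$, put
$$g_i=c_i^{\,r},\qquad \pi_i=I-g_i^\omega,\qquad E_i=\operatorname{im}g_i.$$
Thus $E_i=\ker\pi_i$. The row and column spaces of $\pi_i$ are the row and column kernels of $g_i$, and these contain the corresponding kernels of $c_i$.

Each $g_i$ has length at most $r^6$, so every product of at most $T$ of the $g_i$ is short. In particular, (1) gives
$$\delta\le\operatorname{rank}\pi_i\le(1+\eta)\delta.$$

Define the block matrices
$$M=\begin{pmatrix}\pi_1&\pi_2&\pi_3\end{pmatrix},\qquad M'=\begin{pmatrix}\pi_4\\ \pi_5\end{pmatrix}.$$
We have shown that
$$\operatorname{rank}M\ge(3-4\eta)\delta,\qquad \operatorname{rank}M'\ge(2-2\eta)\delta.\tag{2}$$

### Step 2. Making the independence quantitative

Let $N=\operatorname{diag}(M,M')$. This is a $3r\times4r$ matrix, and its rank $k$ is at most $6\delta$.

Consider $4r\times3r$ matrices $A$, and write each of their twelve $r\times r$ blocks in the basis $B$. The $k$-th elementary symmetric function of the eigenvalues of $NA$ is a polynomial of degree $k$ in the coefficients. This polynomial is nonzero, because $NA$ is an idempotent of rank $k$ when $A$ is a generalised inverse of $N$. So it is nonzero for some choice of coefficients in $\{0,1,\dots,k\}$.

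Fix such an $A$. Then $NA$ has exactly $k$ nonzero eigenvalues, counted with multiplicity. Let $\alpha$ be their product.

The blocks of $NA$ lie in the integer span of $S$. This span is a ring and is finitely generated as an abelian group. Hence $NA$ is integral over $\mathbb Z$, and $\alpha$ is a nonzero algebraic integer. Some Galois conjugate of $\alpha$ therefore has modulus at least $1$. Applying a field automorphism of $\mathbb C$ to all matrix entries preserves products, ranks and linear independence. We may thus assume that
$$|\alpha|\ge1.$$

Next we choose coordinates. Every element of $S$ is a contraction for the norm $\nu(x)=\max_{s\in S}|xs|$. Choose a basis inside the unit ball of $\nu$ whose determinant has maximum modulus. In these coordinates, $|x|_\infty\le\nu(x)\le|x|_1$. From now on $|x|$ is the Euclidean norm in these coordinates, and $\|\cdot\|$ is the operator norm. Then
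$$\|s\|\le r\quad\text{for all }s\in S.\tag{3}$$
This change of basis does not alter $\alpha$.

By (3), we have $\|N\|\le5(1+r)\le r^2$ and $\|A\|\le12r^2\cdot k\cdot r\le r^5$. Let $\sigma_1,\dots,\sigma_k$ be the nonzero singular values of $N$, and suppose that $t$ of them are less than $\theta$. Since $\alpha$ is an eigenvalue of $\bigwedge^k(NA)$,
$$1\le|\alpha|\le\sigma_1\cdots\sigma_k\|A\|^k\le r^{-700t+7k}.$$
Thus $t\le k/100\le6\eta\delta$. Combining this with (2) gives:

> **(4)** The matrix $M$ has at least $(3-10\eta)\delta$ singular values that are at least $\theta$. The matrix $M'$ has at least $(2-8\eta)\delta$ such singular values.

### Step 3. A form that is almost invariant on three large subspaces

Let $w_t$ be the product of $t$ independent uniform choices from the list $g_1,\dots,g_5$. Define
$$Q=\frac1T\sum_{t=0}^{T-1}\mathbb E[w_tw_t^*],\qquad q_j=g_jQg_j^*-Q.$$
Write $\|\cdot\|_F$ for the Frobenius norm, and put $\varphi(v)=\|vQv^*\|_F^2$ for $v\in S$.

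The matrix $vQv^*$ is an average of matrices $ss^*$ with $s\in S$. So (3) gives $0\le\varphi(v)\le r^5$. Moreover,
$$\frac15\sum_jvq_jv^*=\frac1T\bigl(\mathbb E[(vw_T)(vw_T)^*]-vv^*\bigr),$$
and this matrix has Frobenius norm at most $r^{5/2}/T$. Expanding $\varphi(vg_j)=\|vQv^*+vq_jv^*\|_F^2$ therefore gives
$$\frac15\sum_j\|vq_jv^*\|_F^2\le\frac15\sum_j\varphi(vg_j)-\varphi(v)+\frac{2r^5}{T}.$$

Substitute $v=w_t$, take expectations, and sum over $t=1,\dots,T$. The right side telescopes to at most $3r^5$. For some $t$, the expected left side is thus at most $3r^5/T$. Separating the last letter of $w_t$, we find a product $v$ of fewer than $T$ of the $g_i$ such that
$$\|(vg_i)\,q_j\,(vg_i)^*\|\le\xi:=\sqrt{75r^5/T}\qquad\text{for all }i,j.$$
By the choice of $T$, we have $\xi<r^{-13}\theta^4$.

For $i=1,2,3$, put $E_i'=\operatorname{im}(vg_i)^\omega$. This is a subspace of $E_i$. By (1), its codimension in $E_i$ is at most $\eta\delta$. Every $x\in E_i'$ satisfies $x=x(vg_i)^{\omega-1}(vg_i)$. Applying (3) to $(vg_i)^{\omega-1}$ yields
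$$|xq_jx'^*|\le r^2\xi\,|x|\,|x'|\qquad\text{for }x,x'\in E_i'\text{ and all }j.\tag{5}$$

### Step 4. The form is almost invariant on a much larger subspace

We construct a subspace $V_0\subseteq\mathbb C^r$ of codimension at most $32\eta\delta$ such that
$$|xq_jx^*|\le r^7\xi\theta^{-2}|x|^2\qquad\text{for }x\in V_0\text{ and all }j.\tag{6}$$

The map $x\mapsto xM$ takes values in
$$R=\operatorname{im}\pi_1\oplus\operatorname{im}\pi_2\oplus\operatorname{im}\pi_3,$$
which has dimension at most $(3+3\eta)\delta$. By (4), there is a subspace $R'\subseteq R$ of codimension at most $13\eta\delta$ and a linear map $L:R'\to\mathbb C^r$ with
$$L(z)M=z,\qquad |L(z)|\le|z|/\theta.$$

Let $V_1$ consist of the vectors $x$ for which both $(x\pi_1,0,0)$ and $(0,x\pi_2,0)$ lie in $R'$. It has codimension at most $26\eta\delta$. For $x\in V_1$, put
$$x_1=L(x\pi_1,0,0),\qquad x_2=L(0,x\pi_2,0),\qquad x_3=x-x_1-x_2.$$
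Each $x_p$ depends linearly on $x$ and has norm at most $r^2|x|/\theta$. For $p\ne i$ we have $x_p\pi_i=0$, that is, $x_p\in E_i$.

Let $V_0$ consist of those $x\in V_1$ with $x_p\in E_i'$ for all six pairs $p\ne i$. Each of these conditions costs at most $\eta\delta$ dimensions. So $V_0$ has codimension at most $32\eta\delta$.

For $x\in V_0$, any two of $x_1,x_2,x_3$ lie in a common $E_i'$. Expand $xq_jx^*$ into nine terms and apply (5) to each. This proves (6).

### Step 5. A product with large stable corank

Let $j\in\{4,5\}$ and $x\in V_0\cap\operatorname{im}\pi_j$. Then $xg_j=0$, so $xq_jx^*=-xQx^*$. By (6),
$$xQx^*\le r^7\xi\theta^{-2}|x|^2.\tag{7}$$

By (4), there is a subspace of $\mathbb C^{2r}$ of dimension at least $(2-8\eta)\delta$ on which $|yM'|\ge\theta|y|$. Write its vectors as $y=(y_4,y_5)$, and impose the conditions $y_4\pi_4\in V_0$ and $y_5\pi_5\in V_0$. Let $Z$ be the image of the resulting subspace under $M'$. Then
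$$\dim Z\ge(2-8\eta-64\eta)\delta=1.28\,\delta.$$

Let $z=y_4\pi_4+y_5\pi_5\in Z$. Since $Q$ is positive semidefinite, (7) gives
$$zQz^*\le2r^7\xi\theta^{-2}(1+r)^2|y|^2\le r^{10}\xi\theta^{-4}|z|^2.$$
Summing over an orthonormal basis $(z_l)$ of $Z$, we get
$$\sum_lz_lQz_l^*\le r^{11}\xi\theta^{-4}<r^{-2}.$$

By the definition of $Q$, some product $w$ of fewer than $T$ of the $g_i$ satisfies $\sum_l|z_lw|^2<r^{-2}$. Hence $|zw|<|z|/r$ for every nonzero $z\in Z$.

On the other hand, every $x\in\operatorname{im}w^\omega$ satisfies $|x|=|xw\,w^{\omega-1}|\le r|xw|$, by (3). Therefore $Z\cap\operatorname{im}w^\omega=0$, and
$$\operatorname{sc}(w)\ge\dim Z\ge1.28\,\delta.$$
The product $w$ is short, so this contradicts (1). ∎

## 5. Proof of Theorem A

### 5.1 Irreducible monoids containing zero

Assume that $S\subseteq M_n(\mathbb C)$ is irreducible and contains $0$. If $n=1$, some generator is zero, so assume $n\ge2$. Put
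$$P=n^{6003},\qquad \rho_i=\min\{\operatorname{sr}(w):|w|\le P^i\}.$$
The sequence $\rho_i$ is nonincreasing. We prove three facts about it.

**(a)** *If $\rho_i>0$, then $\rho_{i+1}<\rho_i$.*

Choose $w$ attaining $\rho_i$, and apply Lemma 2 to $a=w^n$. The resulting word has length at most $2nP^i+n^2\le P^{i+1}$ and rank less than $\rho_i$.

**(b)** *Let $i<j$ and put $\delta=\rho_i-\rho_j$. If $\delta\ge1$ and*
$$100(\rho_i-\rho_{i+1})\le\delta\le\rho_i/1000,$$
*then $\rho_i-\rho_{j+1}\ge1.01\,\delta$.*

Choose $w$ attaining $\rho_i$. Put $a=w^n$, $E=\operatorname{im}a$ and $r=\dim E=\rho_i$. The elements of $S$ that preserve $E$ restrict to a finite monoid in $\operatorname{End}(E)$. Any word ending in $a$ has its image in $E$, so it has the same stable rank as its restriction to $E$.

By Burnside's theorem on irreducible matrix algebras and Lemma 1, the words of length at most $n^2$ span $M_n(\mathbb C)$. Since $a$ maps onto $E$, the restrictions $(ua)|_E$ with $|u|\le n^2$ span $\operatorname{End}(E)$. Choose a basis $B$ among them.

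Each element of $B$ comes from a word of length at most $2n^2P^i$. A product of at most $3r^4$ of them therefore comes from a word of length at most $P^{i+1}$. Its corank on $E$ is thus at most $d=\rho_i-\rho_{i+1}$.

Now choose $w'$ attaining $\rho_j$, and put $b=(w'^{\,n}a)|_E$. This comes from a word of length at most $2nP^j$, and its corank $\delta'$ is at least $\delta$. If $\delta'\ge1.01\,\delta$, we are done.

Otherwise $100d\le\delta'\le r/900$, and Proposition 4 applies. It gives a word of length at most
$$n^{6000}\cdot2n^2P^j\le P^{j+1}$$
whose stable rank is less than $r-1.01\,\delta'$. This proves (b).

**(c)** *Put $\ell=\lceil101\ln n\rceil$. Then $\rho_{i+2\ell+1}\le0.999\,\rho_i$ for every $i$.*

The choice of $\ell$ gives $0.99^\ell n<1$ and $1.01^\ell\ge n$. Put $j=i+\ell+1$. We may assume $\rho_j>0$.

Write $t_k=\rho_k-\rho_j$. Then $t_i\le n$, and $t_{i+\ell}\ge1$ by (a). So some $k$ with $i\le k<i+\ell$ satisfies $t_{k+1}\ge0.99\,t_k$. Equivalently,
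$$100(\rho_k-\rho_{k+1})\le\rho_k-\rho_j.$$

For $m\ge j$, put $\delta_m=\rho_k-\rho_m\ge1$. By (b), we have $\delta_{m+1}\ge1.01\,\delta_m$ as long as $\delta_m\le\rho_k/1000$. Since $1.01^\ell\ge n$, it follows that $\delta_{j+\ell}>\rho_k/1000$. Hence $\rho_{j+\ell}\le0.999\,\rho_k\le0.999\,\rho_i$, which proves (c).

Applying (c) $O(\log n)$ times gives $\rho_J=0$ for some $J=O(\log^2n)$. A word attaining $\rho_J$ is nilpotent. Its $n$-th power is zero and has length at most
$$nP^J=2^{O(\log^3n)}.$$

### 5.2 Arbitrary monoids containing zero

Take a composition series $\mathbb C^n=V_0\supset V_1\supset\dots\supset V_m=0$ for $S$. On each quotient, $S$ induces a finite irreducible monoid containing zero. By §5.1, there are words $w_i$ of length $2^{O(\log^3n)}$ with $V_{i-1}w_i\subseteq V_i$. Then $w_1\cdots w_m=0$. Since $m\le n$, this proves the bound on the mortality threshold.

### 5.3 Minimum rank

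Let $e\in S$ be an idempotent of minimum rank; we may assume $e\ne0$. By minimality, $eSe$ acts on $\operatorname{im}e$ as a finite group. Let $h$ be an invariant positive definite Hermitian form on $\operatorname{im}e$. Define the Hermitian matrix $Q$ by $xQx^*=h(xe)$. Then
$$e(sQs^*-Q)e^*=0\qquad\text{for all }s\in S.$$

Consider the two spaces
$$D=\operatorname{span}\{sQs^*-Q:s\in S\},\qquad K=\{x:xse=0\text{ for all }s\in S\}.$$
The space $D$ is invariant under the maps $A\mapsto sAs^*$ and has dimension at most $n^2$. The space $K$ is invariant under $S$. The element $e$ acts as zero on both.

Apply §5.2 to these two actions, transposing the first because it is a left action. We obtain words $v$ and $v'$ of length $2^{O(\log^3n)}$ with $vDv^*=0$ and $Kv'=0$.

Suppose $xve=0$. For every $s\in S$,
$$h(xvse)=xv\,sQs^*\,v^*x^*=xvQv^*x^*=h(xve)=0.$$
Thus $xv\in K$, and so $xvv'=0$. We have shown that $\ker(ve)\subseteq\ker(vv')$. Therefore $\operatorname{rank}(vv')\le\operatorname{rank}e$, which completes the proof of Theorem A. ∎

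### 5.4 Consequences for automata

In both corollaries, $F$ has characteristic zero.

**Corollary 5.** Suppose that the states of a synchronizing deterministic finite automaton are distinct points of $F^n$, and that each letter acts as the restriction of an affine map. Then the automaton has a reset word of length $2^{O(\log^3n)}$, however many states it has.

*Proof.* The linear parts of the letters generate a finite monoid on the span of the differences of states. A word resets the automaton exactly when it acts as zero on this span. ∎

**Corollary 6.** Let $f$ be computed by an $n$-state weighted automaton over $F$, and suppose that $f$ takes finitely many values. If some word $z$ satisfies $f(uzv)=0$ for all words $u,v$, then some such $z$ has length $2^{O(\log^3n)}$.

*Proof.* Pass to a minimal automaton. There, the matrix of a word $w$ is determined linearly by the values $f(u_iwv_j)$, for finitely many fixed words $u_i,v_j$. Hence the transition monoid is finite, and the words $z$ in question are exactly its zero products. ∎

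## 6. Proof of Theorem B

Lemma 2 rests on a quadratic identity that holds when no product is zero. The algorithm uses a quartic identity that allows zero products.

We use two published deterministic polynomial-time algorithms:

- deciding whether given invertible rational matrices generate a finite group (Babai, Beals and Rockmore [3]);
- decomposing a semisimple $\mathbb Q$-algebra, given by structure constants, into its simple factors (Friedl and Rónyai [6]).

Let $S$ be the monoid generated by $\Sigma$, and let $\mathcal A$ be its rational span. By Dickson's criterion, the radical of $\mathcal A$ is the kernel of the bilinear form $\operatorname{tr}(xy)$; see [1]. Write $\bar{\mathcal A}$ for the quotient by the radical, and $\bar S$ for the image of $S$.

The following conditions are equivalent, by an argument going back to Schützenberger [17]:

1. every eigenvalue of every element of $S$ is zero or a root of unity;
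2. every element of $S$ has trace in $\{-n,\dots,n\}$;
3. $\bar S$ is finite.

Condition 1 implies 2, since a rational algebraic integer is an integer. Condition 2 implies 3, since an element of $\bar{\mathcal A}$ is determined by its traces against a basis of products. Under condition 3, each $s\in S$ has $s^p-s^q$ nilpotent for some $p\ne q$, which gives 1.

We show how to decide condition 3.

**Coordinates and bit size.** By linear algebra, compute products $b_1,\dots,b_k$ whose images form a basis of $\bar{\mathcal A}$. Represent $s\in\bar{\mathcal A}$ by the vector $(\operatorname{tr}(sb_j))_j\in\mathbb Q^k$.

Whenever the algorithm computes an element of $\bar S$ with a coordinate outside $\{-n,\dots,n\}$, it rejects. This is correct by condition 2, and it keeps all stored elements of polynomial size.

**Integrality.** Start with the list $1,b_1,\dots,b_k$. If $s$ is on the list, $x\in\Sigma$, and $sx$ is outside the integer span of the list, append $sx$.

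Unless we reject, this span is a full-rank sublattice of $\mathbb Z^k$. Its index is initially at most $k!\,n^k$, and each addition at least halves it. So the process ends in polynomial time. When it ends, we know that $\bar S\subseteq\mathbb Z^k$. It remains to decide whether $\bar S$ is bounded.

**A test set for quartics.** Let $\mu(s)$ be the vector of all monomials of degree at most four in the coordinates of $s$. Right multiplication by a generator acts linearly on these vectors. Starting from $1$, breadth-first search therefore finds, in polynomial time, a set $W\subseteq\bar S$ such that $\mu(W)$ and $\mu(\bar S)$ have the same span.

Every polynomial of degree at most four that vanishes on $W$ then vanishes on $\bar S$. In particular, $W$ spans $\bar{\mathcal A}$.

**Testing one simple factor.** Decompose $\bar{\mathcal A}$ into simple factors, and treat each factor $\mathcal C$ in turn. We compute products in $\bar S$ and test conditions on their images in $\mathcal C$. We maintain an idempotent $e\in\bar S$ whose image is nonzero, starting with $e=1$.

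*Case 1: for some $w\in W$, the element $y=ewe$ is nonzero and not invertible in $e\mathcal Ce$.*

The regular trace form of $\mathcal C$ is nondegenerate. So we can find $w'\in W$ with
$$\operatorname{tr}_{\mathcal C}(yw'e)=\operatorname{tr}_{\mathcal C}(yw')\ne0.$$
In particular, $yw'e$ is not nilpotent in $\mathcal C$. Put $m=(2n^2)!$ and compute $e'=(yw'e)^m$ by repeated squaring.

A root of unity of degree at most $n$ has order at most $2n^2$. If $\bar S$ is finite, the minimal polynomial of each of its elements therefore divides $t^n(t^m-1)$. So we may reject if $e'$ is not idempotent.

Otherwise $e'$ is a nonzero idempotent of $e\mathcal Ce$. It differs from $e$, because $y$ is not invertible. Replace $e$ by $e'$ and repeat. The dimension of $e\mathcal Ce$ has decreased, so this case occurs at most $k$ times.

*Case 2: every nonzero $ewe$ with $w\in W$ is invertible in $e\mathcal Ce$.*

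Let $G$ be the group that these elements generate, acting on $e\mathcal Ce$ by right multiplication. Test whether $G$ is finite, and reject if it is not. We claim that if $G$ is finite, then the image of $\bar S$ in $\mathcal C$ is bounded.

Choose a $G$-invariant positive definite quadratic form $h$ on $e\mathcal Ce$ with $h(e)=1$. The quartic polynomial
$$h(ese)\bigl(h(ese)-1\bigr)$$
vanishes for $s\in W$, and hence for all $s\in\bar S$. Thus the image of $e\bar Se$ is bounded.

The linear map
$$s\longmapsto(ewsw'e)_{w,w'\in W}$$
is injective on $\mathcal C$, because $W$ spans $\mathcal C$ and $\mathcal Ce\mathcal C=\mathcal C$. It is bounded on the image of $\bar S$. This proves the claim.

If every simple factor passes, then $\bar S$ is a bounded subset of $\mathbb Z^k$, so it is finite and we accept. Every rejection above implies that $\bar S$ is infinite. This proves the first assertion of Theorem B.

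**The two consequences.** If $\Sigma$ is completely reducible, the radical is zero and $S\cong\bar S$. This gives part 1.

For part 2, let $\Sigma$ consist of integer matrices. If condition 1 fails, Kronecker's theorem gives a product with an eigenvalue of modulus greater than one. Growth is then exponential, and the joint spectral radius exceeds $1$.

If condition 1 holds, put $S$ in block triangular form with irreducible diagonal blocks. The radical acts as zero on these blocks, so each block generates a finite monoid. Products of length $t$ then have norm $O(t^{n-1})$, and the joint spectral radius is at most $1$. ∎
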